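# Logarithmic corrections for spread-out Bak–Sneppen avalanches in four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider avalanches of the spread-out Bak–Sneppen model on $\mathbb Z^4$ and determine the logarithmic corrections to their mean-field behaviour. At distance $\delta$ below the critical threshold, the mean duration is asymptotic to a multiple of $\delta^{-1}|\log\delta|^{3/8}$. At the threshold, the tails of the duration and of the range are asymptotic to multiples of $m^{-1/2}(\log m)^{3/8}$ and $m^{-1/2}(\log m)^{3/16}$. The activity spreads to distance $r$ in a time of order $r^4/(\log r)^{5/8}$. For these models, this disproves and corrects the law $r^4/\log r$ conjectured by Boettcher and Paczuski.

The proof resembles in outline the continuous-time expansion and induction of van der Hofstad and Sakai for the contact process, with the avalanche threshold in the role of time.

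## 1 Introduction and results

### 1.1 Introduction

The Bak–Sneppen model [2] is one of the basic models of self-organized criticality. Every site carries a fitness, and at each step the least fit site and its neighbours receive new independent fitnesses. An avalanche at level $s$ is a run of steps during which the smallest fitness stays below $s$.

Meester and Znamenski [15] reduced the description of the stationary state on the circle to the equality of several critical levels for avalanches. Bounds on these levels were proved in [8]. Recently, Hénard [9] proved their equality and identified the stationary limit for the nearest-neighbour model on $\mathbb Z^d$, for every $d$. He has also studied critical avalanche tails for the anisotropic model in one dimension [10].

The value of the upper critical dimension has been disputed. De Los Rios, Marsili and Vendruscolo [6] proposed 8, Cafiero et al. [5] proposed 6, and Boettcher and Paczuski [4] gave numerical evidence for 4. For $d=4$, the latter authors conjectured [4, Eq. (1)] that the mean distance $r$ of the activity from its starting point after $m$ steps of a critical avalanche obeys
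$$m\asymp r^4/\log r. \tag{1.1}$$
Their simulations also indicated that an avalanche of radius $r$ covers about $r^4/\log r$ sites, and that avalanche statistics carry an unidentified power of a logarithm. To our knowledge, no logarithmic exponent has been established for the model.

We compute these exponents for sufficiently spread-out neighbourhoods. The prediction for the covered volume is confirmed, whereas the logarithm in (1.1) must be raised to the power $5/8$. The proof needs a small parameter and does not cover the nearest-neighbour model simulated in [4].

Our spread-out setting follows van der Hofstad and Sakai [11], who build on [12]. They discretize the contact process and use inclusion-exclusion with the Markov property to write the evolution of its two-point function as a perturbed random walk equation. The perturbation is bounded by diagrams, and the bounds are closed by an induction in time with a running diffusion constant. We analyse a similar perturbed equation for the growth of an avalanche as its level is raised. In four dimensions the perturbation is not integrable, so we must also compute its leading term.

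Extracting logarithms from the flow of a coupling constant is standard in renormalization theory; see [3] for a rigorous instance. Our use of differential equations for moments is close in spirit to Hutchcroft's work on long-range percolation [13].

### 1.2 The spread-out model and main results

Let $U\subset[-L,L]^4\cap\mathbb Z^4$ be a possibly random set consisting of the origin $o$ and exactly $K\ge1$ other sites. Its law is invariant under the lattice symmetries. Put $\mu_0(x)=\mathbb P(x\in U)/(K+1)$ and $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$. We assume that, for some $\eta>0$,
$$1-\hat\mu_0(k)\ge\eta\,(1\wedge L^2|k|^2)\qquad(k\in[-\pi,\pi]^4). \tag{1.2}$$
With $U'$ an independent copy of $U$, the small parameter is
$$\beta=(K+1)^{-2}\max_x\mathbb E\,\#\{(u_1,u_2,u_3)\in U\times U\times(U'\setminus\{o\}):u_1-u_2+u_3=x\}. \tag{1.3}$$
In the following examples, $\eta$ is an absolute constant and $\beta$ can be made arbitrarily small (see Appendix A).

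* **Random neighbours.** The $K$ sites form a uniformly chosen subset of the punctured cube, with $K$ fixed and $L$ large.
* **Fixed neighbours.** $U=\{o\}\cup\{x:(1-\kappa)L\le|x|\le L\}$, with $\kappa$ small and $L\ge L_0(\kappa)$. This gives the usual Bak–Sneppen dynamics on a Cayley graph of $\mathbb Z^4$.

Fitnesses are exponential with mean one; the substitution $p=1-e^{-s}$ gives the uniform convention. Initially all fitnesses are $+\infty$, and $X_1=o$. At step $m$, the sites of $X_m+U_m$ receive new fitnesses, where the $U_m$ are independent copies of $U$. Then $X_{m+1}$ is the site of least fitness.

The *duration* $T_s$ is the first step after which all fitnesses exceed $s$. The *range* is $A_s=\bigcup_{m\le T_s}(X_m+U_m)$, and $N_s=|A_s|$. We usually omit $s$. The *two-point function* is $\tau(x)=\mathbb P(x\in A)$. Define
$$\chi_j=\mathbb EN^j,\quad \chi=\chi_1,\quad D=\mathbb ET,\quad m_j=\sum_x|x|^j\tau(x),\quad n=\frac{\chi_2}{\chi},\quad \xi^2=\frac{m_2}{8\chi}.$$
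Thus $n$ is the size-biased mean volume and $\xi$ is the correlation length. Let $s_c=\sup\{s:\chi(s)<\infty\}$. We write $\sim$ when a ratio tends to 1, and $\asymp$ when it is bounded away from $0$ and $\infty$.

#### 1.2.1 Results below the threshold

**Theorem 1.1.** *Assume (1.2). There is a $\beta_0=\beta_0(\eta)>0$ such that the following holds for $\beta\le\beta_0$. We have $0<s_c<\infty$, and there are $\mathsf a,\mathsf b,\mathsf v\in(0,\infty)$ such that, as $\delta=s_c-s\downarrow0$ and with $\ell=\log(1/\delta)$,*
$$\chi\sim\delta^{-1},\qquad D\sim\mathsf a\,\delta^{-1}\ell^{3/8},\qquad n\sim\mathsf b\,\delta^{-2}\ell^{-3/8},\qquad\xi^2\sim\mathsf v\,\delta^{-1}\ell^{5/16}. \tag{1.4}$$
*Moreover, $\mathsf b=12\pi^2\mathsf v^2$, and $\hat\tau(k/\xi)/\chi\to(1+|k|^2)^{-1}$ for every $k\in\mathbb R^4$.*

In particular, $n\sim6\pi^2\xi^4/\log\xi$, with a constant that does not depend on $U$.

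#### 1.2.2 Results at and above the threshold

At $s=s_c$, define the mean-square displacement of the activity over the first $m$ steps by
$$r_m^2=\frac{\mathbb E\sum_{i\le m\wedge T}|X_i|^2}{\mathbb E[m\wedge T]}.$$

**Theorem 1.2.** *Under the assumptions of Theorem 1.1, there is a $\mathsf c\in(0,\infty)$ such that, as $m\to\infty$,*
$$\mathbb P(N_{s_c}\ge m)\sim\sqrt{\frac{2}{\pi\mathsf b\,m}}\,\big(\tfrac12\log m\big)^{3/16},\qquad
\mathbb P(T_{s_c}\ge m)\sim\sqrt{\frac{2\mathsf a}{\pi\mathsf b\,m}}\,\big(\tfrac12\log m\big)^{3/8}, \tag{1.5}$$
$$r_m^2\sim\mathsf c\,m^{1/2}(\log m)^{5/16}. \tag{1.6}$$
*Furthermore, as $\delta\downarrow0$,*
$$\mathbb P(N_{s_c+\delta}=\infty)\asymp\delta\,|\log\delta|^{3/8}. \tag{1.7}$$

By (1.6), $m$ is asymptotic to a multiple of $r_m^4/(\log r_m)^{5/8}$. This also excludes (1.1) for the unaveraged distance $r=\mathbb E[\,|X_m|\mid T\ge m]$. Indeed, (1.1), (1.5) and Jensen's inequality would give $r_m^2\ge c\,(m\log m)^{1/2}$.

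## 2 Outline of the proof

In this section we state five propositions and deduce Theorem 1.1 from them. They are proved in Sections 3–6, and Theorem 1.2 is proved in Section 6.

### 2.1 Discretization

The *record* of an avalanche is $\Gamma_s=(X_m,U_m)_{m\le T_s}$. For records $\gamma,\gamma'$ and a site $x$ in the range of $\gamma$, let $\gamma\circ_x\gamma'$ be $\gamma$ followed by the translate of $\gamma'$ by $x$. Primes on random variables denote an independent copy at the same level.

**Proposition 2.1 (Forward equation).** *Let $F$ be a function of records that vanishes on infinite records. If $\mathbb E[N|F(\Gamma)|]$ is locally bounded in $s$, then, in integrated form,*
$$\partial_s\mathbb EF(\Gamma)=\mathbb E\sum_{x\in A}\big[F(\Gamma\circ_x\Gamma')-F(\Gamma)\big]. \tag{2.1}$$
*Also $s_c>0$. For $s<s_c$, we have $\chi\ge1/(s_c-s)$, all moments of $T$ are finite, and (2.1) holds with continuous derivatives whenever $F$ grows at most polynomially in $T$.*

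For functions of the duration, (2.1) is Maslov's hierarchy [14]. The case $F=T$ is the identity $\partial_sD=\chi D$ of [16]. We take as our time variable
$$t=\log D(s)=\int_0^s\chi,$$
which runs over $[0,\infty)$ as $s$ runs over $[0,s_c)$. A dot denotes $\partial_t=\chi^{-1}\partial_s$.

### 2.2 Expansion

The range of $\Gamma\circ_x\Gamma'$ is $A\cup(x+A')$. By inclusion-exclusion and (2.1),
$$\partial_s\tau=\tau*\tau-\Pi,\qquad\Pi(y)=\sum_x\mathbb P(x,y\in A)\,\tau(y-x). \tag{2.2}$$
Let $I_x=|A\cap(x+A')|$, and define
$$g_1=\frac{\mathbb E\sum_{x\in A}I_x}{\chi^2},\qquad g_2=\frac{\mathbb E\sum_{x\in A}[2(N+N')I_x-I_x^2]}{\chi\chi_2},\qquad g_3=\frac{\sum_y|y|^2\Pi(y)}{\chi m_2}.$$
These coefficients are nonnegative, and (2.1) gives
$$\dot\chi=(1-g_1)\chi,\qquad\dot\chi_2=(3-g_2)\chi_2,\qquad\dot m_2=(2-g_3)m_2. \tag{2.3}$$
Put $g=g_1+g_2+g_3$. The site $x$ always lies in the overlap and contributes $1/\chi$ to $g_1$. We write $g_0=g_1-1/\chi\ge0$ for the remainder.

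The coupling constant is the density of an avalanche on its own scale,
$$\lambda=\frac{n}{16\pi^2\xi^4},\qquad\text{for which}\qquad\frac{\dot\lambda}{\lambda}=-g_1-g_2+2g_3. \tag{2.4}$$

### 2.3 Bounds on the expansion

The induction hypothesis is that, throughout an interval $[0,t_*]$,
$$g_0\le\varepsilon,\qquad g\le6/\chi+\varepsilon,\qquad\lambda\le\varepsilon. \tag{H}$$
Let $\zeta=\lambda+e^{-t/10}$. In the next two propositions and their proofs, $\varepsilon_0$, $c$, $C$ and the constants implicit in $\lesssim$ and $O(\cdot)$ are positive and depend only on $\eta$.

**Proposition 2.2 (Bounds).** *If (H) holds with $\varepsilon\le\varepsilon_0$, then on $[0,t_*]$,*
$$\chi_j\lesssim\chi n^{j-1}\quad(1\le j\le5),\qquad m_{2j}\lesssim\chi\xi^{2j}\quad(1\le j\le20), \tag{2.5}$$
$$g\le6/\chi+Cg_0^{1/2},\qquad g_1\lesssim\zeta. \tag{2.6}$$

**Proposition 2.3 (Leading terms).** *Under the same hypothesis, on $[0,t_*]$,*
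$$(g_1,g_2,g_3)=\big(\tfrac12,\,2,\,\tfrac7{12}\big)\lambda+O(\lambda^{1+c}+e^{-ct}). \tag{2.7}$$

### 2.4 Implementation of the inductive method

By (2.4) and (2.7), the leading term of $\dot\lambda$ is $-\frac43\lambda^2$. Its sign is what allows us to advance (H).

**Proposition 2.4 (Induction).** *There is an $\varepsilon\le\varepsilon_0$ such that (H) holds for all $t$ when $\beta\le\beta_0(\eta)$. As $t\to\infty$, we then have $\lambda=\frac3{4t}+O(t^{-1-c})$, where the error may depend on the law of $U$.*

### 2.5 Scaling limit

Let $\nu_s$ be the law of the avalanche biased by $N$, together with a uniformly chosen site $X\in A$.

**Proposition 2.5 (Scaling limit).** *Let $\beta\le\beta_0$, $u\ge0$ and $k\in\mathbb R^4$. As $s\uparrow s_c$,*
$$\nu_s\big[e^{-uN/n+ik\cdot X/\xi}\big]\to\frac1{\sqrt{1+2u}+|k|^2},\qquad\nu_s\Big[\Big|\frac{\chi T}{DN}-1\Big|\Big]\to0. \tag{2.8}$$

*Proof of Theorem 1.1 assuming Propositions 2.1–2.5.* Up to integrable errors, $g_1,g_2,g_3$ equal $\frac3{8t},\frac3{2t},\frac7{16t}$. By (2.3), the quantities $\chi,\chi_2,m_2$ are therefore asymptotic to positive multiples of
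$$e^tt^{-3/8},\qquad e^{3t}t^{-3/2},\qquad e^{2t}t^{-7/16}.$$
Since $\partial_s(1/\chi)=g_1-1\to-1$, we have $s_c<\infty$ and $\chi\sim1/\delta$. Hence $t\sim\ell$, and $D=e^t\sim\mathsf a\delta^{-1}\ell^{3/8}$. Substitution gives (1.4). The relation between $\mathsf b$ and $\mathsf v$ restates $\lambda\sim3/(4\ell)$, and the last assertion is (2.8) with $u=0$. ∎

## 3 The expansion

### 3.1 Proof of Proposition 2.1

Fix a finite record $\gamma$, and let $P_s(\gamma)=\mathbb P(\Gamma_s=\gamma)$. We first recall an observation from [15]: given $\Gamma_s=\gamma$, the final fitnesses on its range are independent and distributed as $s+\mathrm{Exp}(1)$. Indeed, the event requires these final values to exceed $s$. Once they do, they play no further part in the event, because each minimum selected during the avalanche is at most $s$ and is then overwritten.

Now raise the level by $\epsilon$. Cut $\Gamma_{s+\epsilon}$ at the steps after which all fitnesses exceed $s$. The probability that it equals $\gamma$ and has one piece is $P_s(\gamma)e^{-\epsilon N(\gamma)}$.

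Each further piece starts at a site with fitness in $(s,s+\epsilon]$. It is a translate of an independent avalanche at level $s$, since all the old fitnesses exceed $s$. The probability that two of the values drawn in the first $T(\gamma)$ steps lie in $(s,s+\epsilon]$ is $O_\gamma(\epsilon^2)$, uniformly in $s$. Thus
$$P_{s+\epsilon}(\gamma)-P_s(\gamma)=\epsilon\sum_{\alpha\circ_x\alpha'=\gamma}P_s(\alpha)P_s(\alpha')-\epsilon N(\gamma)P_s(\gamma)+O_\gamma(\epsilon^2).$$
Let $\epsilon\downarrow0$, integrate in $s$, and sum against $F(\gamma)$. Tonelli's theorem for $|F|$ justifies the summation and gives (2.1).

If at most $j$ fitnesses lie below $s$, the avalanche ends within $j$ steps with probability at least $e^{-s(K+1)j}$. Hence $T<\infty$ almost surely on $\{N<\infty\}$. For $h>0$, put $M(s,h)=1-\mathbb Ee^{-hN}$. By (2.1) and concavity in $h$,
$$\partial_sM=\mathbb E\sum_{x\in A}e^{-hN}\big(1-e^{-h|(x+A')\setminus A|}\big)\le M\,\partial_hM\le M^2/h. \tag{3.1}$$
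Here $M$ is $C^1$, because only finitely many ranges of each size are possible and the probability of each is continuous in $s$. Integrating (3.1) gives
$$M(s+\delta,h)\le\frac{M(s,h)}{1-\delta M(s,h)/h} \tag{3.2}$$
whenever the denominator is positive. Dividing by $h$ and letting $h\downarrow0$ shows that $s_c\ge s+1/\chi(s)$ whenever $\chi(s)<\infty$.

Finally, let $y_j=\mathbb E[T^je^{-hT}]$. Since $N\le(K+1)T$,
$$\partial_sy_1\le\chi y_1,\qquad\partial_sy_j\le(K+1)\sum_{i=0}^{j-1}\binom ji y_{i+1}y_{j-i}\quad(j\ge2).$$
Each right side is affine in the highest moment. Gronwall's inequality and induction on $j$ bound $y_j$ uniformly in $h$, and locally uniformly in $s<s_c$. The remaining assertions follow by letting $h\downarrow0$ and using uniform integrability. ∎

### 3.2 Expansion for the higher-point functions

Let $\mu=\tau/\chi$, and define on $\mathbb Z^4\times\mathbb Z^4$
$$\mu_2(y_1,y_2)=\frac{\mathbb P(y_1,y_2\in A)}{\chi_2},\qquad\rho_3(z_1,z_2)=\frac{\sum_y\mathbb P(y,y+z_1,y+z_2\in A)}{n\chi_2}.$$
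The *projections* of a function of $(y_1,y_2)$ are its push-forwards under $y_1$, $y_2$ and $y_2-y_1$. We call those of $\mu_2$ respectively $\sigma,\sigma,\rho$. The three projections of $\rho_3$ coincide, and we call them $J$. All these functions are even. Let
$$Sf(y_1,y_2)=\sum_v\mu(v)\big[f(y_1-v,y_2)+f(y_1,y_2-v)+f(y_1-v,y_2-v)\big].$$

**Lemma 3.1.** *There are nonnegative functions $\Pi_0,\Pi_2,\Pi_3$ such that, in $\ell^1$,*
$$\dot\mu=\mu*\mu-(1-g_0)\mu-\Pi_0, \tag{3.3}$$
$$\dot\mu_2=S\mu_2-(3-g_2)\mu_2-\Pi_2, \tag{3.4}$$
$$\dot\rho_3=S\rho_3-(4+g_1-2g_2)\rho_3+B-\Pi_3, \tag{3.5}$$
*where*
$$B(z_1,z_2)=\sum_v\rho(v)\big[\mu_2(v+z_1,v+z_2)+\mu_2(v-z_2,v+z_1-z_2)+\mu_2(v-z_1,v+z_2-z_1)\big].$$
*Moreover, $\Pi_0\le\mu*\mu$, $\|\Pi_0\|_1=g_0$, $\|\Pi_2\|_1=g_2$, and*
$$\|\Pi_3\|_1\le3(\chi n)^{-2}\,\mathbb E\sum_{x\in A}(N+N')^2I_x.$$

*Proof.* The term $x=y$ of $\Pi(y)$ is $\tau(y)$. So (2.2) gives (3.3) with $\Pi_0=(\Pi-\tau)/\chi^2$.

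For the other two equations, replace each indicator of $A\cup(x+A')$ in (2.1) by the larger function $1_A+1_{x+A'}$, and expand the products. For two points, the terms with one or both points in $x+A'$ give $S\mu_2$. For three points, the terms with one, two or three points in $x+A'$ give $S\rho_3$, $B$ and $\rho_3$ respectively.

For $j$ points, the overcount is nonnegative and has total mass $\mathbb E\sum_{x\in A}[(N+N')^j-(N+N'-I_x)^j]$. The derivatives of the normalizing factors are given by (2.3). ∎

From (3.3) and the projections of (3.4)–(3.5), we obtain
$$\dot f\le2\mu*f-(2-O(g))f\qquad\text{for }f=\mu*\mu,\ \rho,\ \sigma, \tag{3.6}$$
$$\dot J=2\mu*J-(3+g_1-2g_2)J+\rho+2\sigma*\rho-\bar\Pi_3, \tag{3.7}$$
where $\bar\Pi_3$ is a projection of $\Pi_3$.

Finally, let $w(z)=\xi^{-2}\sum_y|y|^2\mu_2(y-z,y)$, and let $\langle\cdot,\cdot\rangle$ be the $\ell^2$ inner product. The independence of $A$ and $A'$ gives
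$$g_1=n\langle\rho,\mu\rangle,\qquad g_2=2n\langle J,\mu\rangle+2n\langle\rho,\sigma\rangle-n^2\langle\rho_3,\mu_2\rangle,\qquad g_3=\tfrac18n\langle w,\mu\rangle. \tag{3.8}$$

## 4 Bounds on the expansion

In this section we assume (H). Proposition 2.2 is proved in Sections 4.1–4.3, and Proposition 2.3 in Section 4.4. We decrease $\varepsilon_0$ finitely many times.

### 4.1 Moments

Since $\chi\ge2$, we have $1-g_1\ge\frac12-\varepsilon\ge\frac13$. Hence $\chi\ge2e^{t/3}$, and
$$g\le3e^{-t/3}+\varepsilon,\qquad\int_r^tg\le9+\varepsilon(t-r). \tag{4.1}$$
Let $V=n/\zeta$. Then $V\lesssim\xi^4$, $V(0)\asymp K+1$, and $\dot V/V\le2.1+O(g)$. Also $\xi(0)\asymp L$ by (1.2), so that $\xi\gtrsim e^{t/3}$.

We will repeatedly use the following comparison. Suppose that $y\ge0$, $b\ge0$, $a>2.1b$ and $y(0)\lesssim V(0)^{-b}$. Then
$$\dot y\le-(a-O(g))\,y+O(V^{-b})\quad\Longrightarrow\quad y\lesssim V^{-b}. \tag{4.2}$$
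This follows from (4.1) and Gronwall's inequality for $yV^b$, once $\varepsilon_0$ is small.

By (2.1), (2.2) and the symmetry of $\tau$,
$$\partial_s\chi_j\le(j+1)\chi\chi_j+\sum_{i=1}^{j-2}\binom ji\chi_{i+1}\chi_{j-i},\qquad\partial_sm_{2j}\le2\chi m_{2j}+C\sum_{i=1}^{j-1}m_{2i}m_{2j-2i}.$$
We use induction on $j$. For $j\ge3$, (4.2) applies to $y=\chi_j/(\chi n^{j-1})$ with $(a,b)=(j-2,0)$. For $j\ge2$, it applies to $y=m_{2j}/(\chi\xi^{2j})$ with $(a,b)=(j-1,0)$. This proves (2.5).

Write $I_x=1+(I_x-1)$ and use $I_x\le N'$. The Cauchy–Schwarz inequality gives
$$g_2\le\frac4\chi+\frac{2g_0^{1/2}\,\mathbb E[NN'(N+N')^2]^{1/2}}{\chi_2},\qquad g_3\le\frac1\chi+\frac{g_0^{1/2}}{8\xi^2}\Big(\sum_y|y|^4(\mu*\mu)(y)\Big)^{1/2}.$$
With (2.5), this proves the first bound in (2.6). The same argument, using $\chi_5$, gives
$$\|\Pi_3\|_1\lesssim g_1^{1/2}. \tag{4.3}$$
We also record that
$$\sum_y|y|^{20}\sigma(y)\le(\chi_3m_{40})^{1/2}/\chi_2\lesssim\xi^{20}. \tag{4.4}$$

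### 4.2 The two-point function

We compare $\mu$ with the random walk Green function $G$ of the same mass and variance:
$$\hat G(k)=\frac1{1+\xi^2\omega(k)},\qquad\omega(k)=2\sum_{i=1}^4(1-\cos k_i).$$
By (2.3),
$$\dot G=(1+g_1-g_3)(G*G-G). \tag{4.5}$$
We have $G=\int_0^\infty e^{-u}p_{\xi^2u}\,du$, where $\hat p_u=e^{-u\omega}$. The standard heat kernel bounds $\|p_u\|_\infty\lesssim u^{-2}$ and $\|p_u(\cdot-y)-p_u\|_1\lesssim|y|u^{-1/2}$ give
$$\|G\|_{3/2}\lesssim\xi^{-4/3},\qquad\|G*G\|_4\lesssim\xi^{-3},\qquad\|G(\cdot-y)-G\|_1\lesssim|y|/\xi. \tag{4.6}$$

**Lemma 4.1.** *At time $t$, for every $0\le R\le t$,*
$$\|\hat\mu-\hat G\|_\infty\lesssim e^{-R/3}+e^R\sup_{[t-R,t]}g. \tag{4.7}$$
*The set $E=\{k\in[-\pi,\pi]^4:\hat\mu(k)>\frac1{10}\}$ has measure $O(1/V)$.*

*Proof.* We first show that
$$1-\hat\mu(k)=\xi^2|k|^2+O(\xi^4|k|^4),\qquad1-\hat\mu(k)\gtrsim1\wedge\xi^2|k|^2. \tag{4.8}$$
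The first estimate follows from (2.5) and lattice symmetry. It implies the second when $\xi|k|\le c_1$, for a small constant $c_1$.

Otherwise, consider the first time at which $\xi|k|\ge c_1$. At that time, $1-\hat\mu(k)\ge\alpha$ for a constant $\alpha\in(0,\frac12]$. This follows from (1.2) if the time is zero, and from the first estimate if it is positive. By (3.3), the derivative of $1-\hat\mu(k)$ at the value $\alpha$ is at least $\alpha(1-\alpha)-2\varepsilon>0$. The lower bound therefore persists, which proves (4.8). The function $\hat G$ also satisfies (4.8).

The time-$R$ flow of $\dot z=z^2-z$ on $[-1,1]$ is $\Lambda(z)=e^{-R}z/(1-z+e^{-R}z)$. It is $e^R$-Lipschitz, and $|\Lambda(z)|\le e^{-R}/(1\wedge(1-z))$. By (3.3) and (4.5), both $\hat\mu$ and $\hat G$ follow this flow from time $t-R$, with error $O(e^R\sup g)$.

If $\xi^2|k|^2\le e^{-2R/3}$ at time $t-R$, their starting values differ by $O(e^{-4R/3})$. If not, (4.8) shows that $\Lambda$ maps both starting values to $O(e^{-R/3})$. This proves (4.7).

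Fix $R$ large, and then take $\varepsilon_0$ small and $t_0$ large. For $t\ge t_0$, (4.1) and (4.7) give $E\subset\{\hat G>\frac1{20}\}$, which has measure $O(\xi^{-4})$. For $t\le t_0$, Parseval's identity gives $|E|\lesssim\|\mu\|_2^2\le1/\chi\lesssim1/V$. ∎

### 4.3 Diagrammatic bounds

Call a function $f$ on $\mathbb Z^4$ *$p$-regular* if $\|f\|_1\lesssim1$ and $\|f\|_p\lesssim V^{1/p-1}$. By interpolation, it is then $q$-regular for $1\le q\le p$.

**Lemma 4.2.** *The function $\mu$ is $\frac32$-regular, and $\rho,\sigma,J$ are $4$-regular. Also $\|\mu_2\|_2+\|\rho_3\|_2\lesssim1/V$.*

*Proof.* At time zero, all these functions have mass one. Those on $\mathbb Z^4$, including $\mu*\mu$, are at most $(K+1)^{-1}$, and those on $\mathbb Z^8$ are at most $(K+1)^{-2}$. This gives the initial conditions for (4.2). The masses remain bounded by (2.5).

If $\|f\|_1\lesssim1$, splitting the Fourier integral according to $E$ gives
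$$\langle f,\mu*f\rangle\le\tfrac1{10}\|f\|_2^2+O(1/V). \tag{4.9}$$
For $f=\mu*\mu,\rho,\sigma$, it follows from (3.6) that
$$\partial_t\|f\|_2^2\le-(3-O(g))\|f\|_2^2+O(1/V).$$
By (4.2), these functions are 2-regular. The same inequality then holds for $J$ by (3.7), because $\|\rho+2\sigma*\rho\|_2\lesssim V^{-1/2}$.

Next, (3.3) and the regularity of $\mu*\mu$ give
$$\partial_t\|\mu\|_{3/2}\le-(1-g_0)\|\mu\|_{3/2}+O(V^{-1/3}),$$
so $\mu$ is $\frac32$-regular. For 2-regular $f$, Young's inequality now gives $\|\mu*f\|_4\le\|\mu\|_{4/3}\|f\|_2\lesssim V^{-3/4}$. We may thus apply (4.2) with $(a,b)=(2,\frac34)$, first to $\|\rho\|_4$ and $\|\sigma\|_4$, and then to $\|J\|_4$.

Finally, let $f\ge0$ be a function on $\mathbb Z^8$ with 2-regular projections. The Fourier multiplier of $S$ is $\hat\mu(k_1)+\hat\mu(k_2)+\hat\mu(k_1+k_2)$. When one of $k_1,k_2,k_1+k_2$ is fixed, Parseval's identity bounds the integral of $|\hat f|^2$ over the remaining variable by the squared $\ell^2$ norm of a projection. This is $O(1/V)$, so
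$$\langle f,Sf\rangle\le\tfrac3{10}\|f\|_2^2+O(V^{-2}).$$
By (3.4), we can apply (4.2) to $\|\mu_2\|_2^2$ with $(a,b)=(5,2)$. Since $\|B\|_2\le3\|\mu_2\|_2$, (3.5) allows the same for $\|\rho_3\|_2^2$. ∎

By (3.8) and Lemma 4.2,
$$g_1\le n\|\rho\|_3\|\mu\|_{3/2}\lesssim n/V=\zeta,\qquad n^2\langle\rho_3,\mu_2\rangle\lesssim\zeta^2. \tag{4.10}$$
This completes the proof of Proposition 2.2. It also shows that $g\lesssim\zeta^{1/2}$.

### 4.4 Evaluation of the diagrams

We now prove Proposition 2.3 at a fixed time $t$. If $\lambda(t)<e^{-t/20}$, then (2.7) follows from $g\lesssim\zeta^{1/2}$. We therefore assume that
$$\Theta=\log(1/\lambda(t))\le t/20,$$
and call a quantity *negligible* if it is $O(e^{-c\Theta})$.

For $r\in[t-4\Theta,t]$, (2.4) and (4.1) give $e^{-4\Theta/3}\lesssim\lambda(r)\lesssim e^{-2\Theta/3}$, while $e^{-r/10}\le e^{-8\Theta/5}$. On this interval, therefore,
$$\zeta\asymp\lambda,\qquad V\asymp\xi^4,\qquad g\lesssim e^{-\Theta/3}.$$
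In addition, $g\le\frac12$ there by (4.1), and $1/\xi$ is negligible.

**Step 1: $\|\mu-G\|_1$ is negligible on $[t-2\Theta,t]$.** By (4.7) with $R=\Theta/4$, the norm $\|\hat\mu-\hat G\|_\infty$ is negligible on $[t-3\Theta,t]$. Let $f=\mu*\mu-G*G$. The Hausdorff–Young inequality gives
$$\|f\|_2^2\lesssim\|\hat\mu-\hat G\|_\infty\big(\|\mu\|_{3/2}^3+\|G\|_{3/2}^3\big),$$
so $\xi^2\|f\|_2$ is negligible. For $R\ge1$, splitting the sum at $|x|=R\xi$ gives $\|f\|_1\lesssim R^2\xi^2\|f\|_2+R^{-2}$. Hence $\|f\|_1$ is negligible. The claim follows by integrating $\partial_t(\mu-G)=-(\mu-G)+f+O_{\ell^1}(g)$ over a time $\Theta$.

**Step 2: $\|\mu_2-Y\|_1$ is negligible on $[t-\Theta,t]$,** where
$$Y(y_1,y_2)=\sum_vG(v)\,G(y_1-v)\,G(y_2-v).$$
Let $S^G$ be the operator $S$ with $G$ in place of $\mu$. By (3.4) and Step 1, up to a negligible error in $\ell^1$,
$$\dot\mu_2=(1+g_1-g_3)(S^G-3)\mu_2.$$
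By (4.5), the propagator of this equation from time $r'$ to time $r$ has multiplier $\hat Q(k_1)\hat Q(k_2)\hat Q(k_1+k_2)$, where
$$\hat Q=\hat G_r/\hat G_{r'}=a+(1-a)\hat G_r,\qquad a=\xi(r')^2/\xi(r)^2.$$
This is a probability kernel, so the error accumulated in time $\Theta$ is negligible.

Take $r'=r-\Theta$, for which $a\le e^{-\Theta/2}$. Then $\mu_2$ at time $r$ differs negligibly from the convolution of $Y$ at time $r$ with $\mu_2$ at time $r'$. By (4.4) and (4.6), this convolution is within $O(a^{1/2})$ of $Y$, which proves the claim. Taking projections shows that $\rho$ and $\sigma$ differ negligibly from $G^{*2}$ in $\ell^1$.

**Step 3: $\|J-J_*\|_1$ is negligible at time $t$,** where $J_*=G^{*2}+2G^{*3}$. By (4.5),
$$\dot J_*=2G*J_*-3J_*+G^{*2}+2G^{*4}+O_{\ell^1}(g).$$
By (3.7), (4.3) and Steps 1–2, $J$ satisfies the same equation on $[t-\Theta,t]$, with a negligible error. The homogeneous equation contracts the $\ell^1$ norm at rate 1, and the claim follows.

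**Step 4: replacement in the diagrams.** Define $w_*$ from $Y$ as $w$ was defined from $\mu_2$. By Step 2, (4.4) and the Cauchy–Schwarz inequality, $\|w-w_*\|_1$ is negligible. Hölder's inequality and (4.4) give $w\le\rho^{9/10}\tilde w^{1/10}$ for a function $\tilde w$ with $\|\tilde w\|_1\lesssim1$. Thus $w$ is $q$-regular with $q=\frac{40}{13}>3$, and so is $w_*$.

Suppose that $f,f_*$ are $q$-regular, that $\phi,\phi_*$ are $\frac32$-regular, and that both differences are negligible in $\ell^1$. With $q'<\frac32$ the exponent conjugate to $q$,
$$|\langle f,\phi\rangle-\langle f_*,\phi_*\rangle|\le\|f-f_*\|_3\|\phi\|_{3/2}+\|f_*\|_q\|\phi-\phi_*\|_{q'}\lesssim e^{-c\Theta}\xi^{-4},$$
by interpolation. Write $c_j=G^{*j}(o)$. By (3.8) and (4.10), up to errors $O(\lambda^{1+c})$,
$$g_1=nc_3,\qquad g_2=2n(c_3+3c_4),\qquad g_3=nc_3+\frac n{8\xi^2}\sum_y|y|^2G(y)G^{*2}(y). \tag{4.11}$$

**Step 5: the integrals.** Since $\omega(k)=|k|^2+O(|k|^4)$, rescaling $k$ by $\xi$ gives, for $j=3,4,5$,
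$$c_j=\frac{1+O(1/\xi)}{16\pi^2\xi^4}\int_0^\infty\frac{u\,du}{(1+u)^j}=\frac{1+O(1/\xi)}{16\pi^2\xi^4\,(j-1)(j-2)}.$$
Similarly,
$$\sum_y|y|^2G(y)G^{*2}(y)=2\int_{[-\pi,\pi]^4}\hat G\,|\nabla\hat G|^2\frac{dk}{(2\pi)^4}=8\xi^2(c_4-c_5)\big(1+O(1/\xi)\big).$$
The coefficients of $\lambda$ in (4.11) are therefore
$$\tfrac12,\qquad2\big(\tfrac12+\tfrac36\big)=2,\qquad\tfrac12+\tfrac16-\tfrac1{12}=\tfrac7{12}.$$
This completes the proof of Proposition 2.3. ∎

## 5 Inductive argument

In this section we prove Proposition 2.4.

### 5.1 Initialization

Let $H=\chi_2\rho$ and $\tau^\circ=\tau-1_{\{o\}}$. By (3.4), (2.2) and $\Pi\ge\tau$,
$$\partial_sH\le\chi H+2\tau*H,\qquad\partial_s\tau^\circ\le\tau*\tau^\circ.$$
Hence $\|H*\tau^\circ\|_\infty$ grows by a factor of at most $e^{4t}$ from its initial value, which is $(K+1)^2\beta$ by (1.3). Since $g_0=\chi^{-2}(H*\tau^\circ)(o)$, we obtain
$$g_0\le e^{4t}\beta. \tag{5.1}$$

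Initially, $H*\tau^\circ$ has mass $K(K+1)^2$ and is supported in $[-3L,3L]^4$. Thus $\lambda(0)\asymp K/L^4\lesssim\beta$. The bounds (2.5) hold directly at time zero, and hence so does the first bound in (2.6). For any fixed $\varepsilon$, it follows that (H) holds strictly at time zero when $\beta$ is small.

### 5.2 Advancement

Assume (H) on $[0,t_*]$. By (2.4) and (2.7),
$$\Big|\frac{\dot\lambda}\lambda+\frac43\lambda\Big|\le C\lambda^{1+c}+Ce^{-ct}, \tag{5.2}$$
where we may take $c<1$. Fix $\varepsilon\le\varepsilon_0$ with $C\varepsilon^c\le1$. Then $\dot\lambda/\lambda\le Ce^{-ct}$, so $\lambda\lesssim\beta$ on $[0,t_*]$. By (2.6) and (5.1),
$$g_0\lesssim e^{4t}\beta\wedge(\beta+e^{-t/10})\lesssim\beta^{1/50},\qquad g\le6/\chi+O(\beta^{1/100}).$$
For $\beta\le\beta_0(\eta)$, (H) therefore holds on $[0,t_*]$ with $\varepsilon/2$ in place of $\varepsilon$. By continuity, it holds for all $t$.

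From now on, constants may depend on the law of $U$. For $y=1/\lambda$, (5.2) gives $|\dot y-\frac43|\le1+Ce^{-ct}y$, so $y\asymp t$ for $t\ge1$. Substituting this in (5.2) gives $\dot y=\frac43+O(t^{-c})$. This completes the proof of Proposition 2.4. ∎

## 6 Scaling limit and the critical avalanche

### 6.1 Proof of Proposition 2.5

Let $F(s,h,k)=\mathbb E[e^{-hN}\sum_{x\in A}e^{ik\cdot x}]$. Ignoring the overlap in (2.1) changes the summand by at most $hI_x$ for $M$, and by at most $2I_x$ for $F$. Hence
$$\partial_sM=M\partial_hM+O(hg_1\chi^2),\qquad\partial_sF=F^2+M\partial_hF+O(g_1\chi^2).$$
Keep $k$ fixed, and follow a curve with $dh/ds=-M$. Along it, put
$$u=hn,\qquad v=Mn/\chi,\qquad z=\xi^2|k|^2,\qquad f=F/\chi.$$
Then $0\le v\le u$ and $|f|\le1$. Since $g\to0$,
$$\dot u=2u-v+o(u),\qquad\dot v=v+o(u),\qquad\dot z=z+o(z),\qquad\dot f=f^2-f+o(1).$$
Taylor's theorem and (2.5) also give, uniformly in time,
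$$v=u-\tfrac12u^2+O(u^3),\qquad f=1-u-z+O(u^2+z^2). \tag{6.1}$$

Prescribe the values of $u$ and $z$ at time $t$, follow the curve backwards, and let $t\to\infty$. After a shift of time, every sequence has a subsequence that converges locally uniformly on $(-\infty,0]$. The limit satisfies (6.1) and the four equations without error terms.

In the limit, $u\to0$ and $f\to1$ as the time $r\to-\infty$. The functions $v$, $z$ and $1/f-1$ are multiples of $e^r$, and $u-v$ is a multiple of $e^{2r}$. Thus (6.1) forces $u-v=v^2/2$ and $1/f-1=v+z$. Consequently,
$$\frac n\chi M(s,u/n)\to\sqrt{1+2u}-1, \tag{6.2}$$
and the first limit in (2.8) holds.

For the second limit, put $\vartheta=D/\chi$ and $W=T-\vartheta N$. Then $\mathbb EW=0$ and $\dot\vartheta=g_1\vartheta$, so (2.1) gives
$$\partial_s\mathbb EW^2=\chi\mathbb EW^2+\mathbb E\sum_{x\in A}\big[2\vartheta(W+W')I_x+\vartheta^2I_x^2\big]-2g_1\chi\vartheta\,\mathbb E[NW].$$
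Both $\mathbb E\sum_xI_x^2$ and $\mathbb E\sum_xNI_x$ are at most $g_2\chi\chi_2$. The variable $\mathbb E[\sum_xI_x\mid\Gamma]$ is at most $\chi N$, so its second moment is at most $g_2\chi^2\chi_2$. For $y=\mathbb EW^2/(\vartheta^2\chi_2)$, the Cauchy–Schwarz inequality now gives
$$\dot y\le-(2-g_2)y+(4g_2^{1/2}+2g_1)y^{1/2}+g_2.$$
Hence $y\to0$. For every $a>0$,
$$\nu_s\big(|W|>a\vartheta N,\ N>an\big)\le y/a^3\to0.$$
The limiting law of $N/n$ has no atom at zero, so $T/(\vartheta N)\to1$ in $\nu_s$-probability. This variable is nonnegative and has mean exactly 1, so it converges in $L^1$. ∎

### 6.2 Critical tails

We prove (1.5). Fix $R>2$. For small $h$, choose $s=s_c-\delta$ with $hn=R^2$. By (1.4), $\ell\sim\ell_h:=\frac12\log(1/h)$. By (6.2),
$$M(s,h)\sim\frac{\sqrt{1+2R^2}-1}{R}\sqrt{h/\mathsf b}\;\ell_h^{3/16},\qquad\lim_{h\downarrow0}\frac{\delta M(s,h)}h\le\frac{\sqrt2}R.$$
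Using monotonicity in $s$ and (3.2), and then letting $R\to\infty$, we obtain
$$M(s_c,h)\sim\sqrt{2h/\mathsf b}\;\ell_h^{3/16}. \tag{6.3}$$

For the duration, let $\tilde M=1-\mathbb Ee^{-hT}$ and $\Phi=\mathbb E[Ne^{-hT}]$. By (2.1), $\partial_s\tilde M=\Phi\tilde M$ and $\partial_s\Phi\le\Phi^2$. If $\delta\Phi(s,h)<1$, it follows that
$$1\le\frac{\tilde M(s_c,h)}{\tilde M(s,h)}=\exp\int_s^{s_c}\Phi\le\frac1{1-\delta\Phi(s,h)}. \tag{6.4}$$
Now choose $s$ with $h\vartheta n=R^2$, and note that $\vartheta n\sim\mathsf{ab}\,\delta^{-2}$. By (2.8),
$$\delta\Phi(s,h)\to(1+2R^2)^{-1/2},\qquad|\tilde M(s,h)-M(s,\vartheta h)|\le h\,\mathbb E|W|=o(\chi/n).$$
Applying (6.2) and (6.4), and letting $R\to\infty$, gives
$$\tilde M(s_c,h)\sim\sqrt{2\mathsf ah/\mathsf b}\;\ell_h^{3/8}. \tag{6.5}$$

Karamata's Tauberian theorem [7, Section XIII.5] states the following. If $a_i\ge0$ and $\sum_ia_ie^{-hi}\sim h^{-p}l(1/h)$, with $p>0$ and $l$ slowly varying, then $\sum_{i\le m}a_i\sim m^pl(m)/\Gamma(p+1)$. If $(a_i)$ is also monotone, then $a_m\sim m^{p-1}l(m)/\Gamma(p)$. Applying this to the tail probabilities with $p=\frac12$, we obtain (1.5) from (6.3) and (6.5).

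### 6.3 Spread of the activity

We prove (1.6). For $j=0,2$, let
$$Z_j=\mathbb E\sum_{i\le T}e^{-h(i-1)}|X_i|^j,\qquad\Psi=\mathbb E\Big[e^{-hT}\sum_{x\in A}|x|^2\Big].$$
By (2.1) and symmetry,
$$\partial_sZ_0=\Phi Z_0,\qquad\partial_sZ_2=\Phi Z_2+\Psi Z_0,\qquad\partial_s\Psi\le2\Phi\Psi.$$
Almost surely no fitness equals $s_c$, so $T_s\uparrow T_{s_c}$ as $s\uparrow s_c$. Since $Z_2=0$ at $s=0$, we conclude that
$$\frac{Z_2(s_c,h)}{Z_0(s_c,h)}=\int_0^{s_c}\Psi(s,h)\,ds. \tag{6.6}$$

Put $\delta_h=\sqrt{2\mathsf{ab}h}$ and $s=s_c-r\delta_h$. For fixed $r>0$, we have $2h\vartheta n\to r^{-2}$. By (2.5), $|X|^2/\xi^2$ is uniformly integrable under $\nu_s$. Hence (2.8) gives
$$\Psi(s,h)\sim\frac{8\chi\xi^2}{1+r^{-2}}\sim\frac{8\mathsf v\,\ell_h^{5/16}}{\delta_h^2\,(1+r^2)}.$$
The same expression bounds $\Psi$ up to a constant, uniformly in $r$. For $r\ge1$, this follows from $\Psi\le m_2$ and (1.4). For $r\le1$, it follows from $\partial_s\Psi\le2\Phi\Psi$ and (6.4) applied at $r=1$, where $\delta\Phi\to2^{-1/2}$.

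By dominated convergence, (6.6) is asymptotic to $4\pi\mathsf v\,\ell_h^{5/16}/\delta_h$. Since $Z_0=\tilde M/(1-e^{-h})$, the functions $Z_0(s_c,h)$ and $Z_2(s_c,h)$ are asymptotic to positive multiples of $h^{-1/2}\ell_h^{3/8}$ and $h^{-1}\ell_h^{11/16}$. Karamata's theorem, applied to both, gives (1.6).

### 6.4 Infinite avalanches

To prove (1.7), we complement (3.1) by a lower bound, in the manner of Aizenman and Barsky [1]. For the nearest-neighbour model, survival above $s_c$ is due to Hénard [9].

Let $2\le|A|\le|A'|<\infty$, and put $\varphi(y)=|(A+y)\setminus A|/|A|$. This function is subadditive, and $\sum_y(1-\varphi(y))=|A|$. Let $P=\{\varphi\le\frac1{32}\}$. The 16-fold sumset of $P$ lies in $\{\varphi\le\frac12\}$, which has at most $2|A|$ elements. In $\mathbb Z^4$, this sumset has at least $16|P|-15$ elements. Thus $|P|\le\frac58|A|$, and
$$\sum_{x\in A}|(x+A')\setminus A|=|A|\sum_{y\in A'}\varphi(y)\ge\frac{|A||A'|}{100}.$$
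By the identity in (3.1) and concavity,
$$\partial_sM\ge\tfrac1{100}\,\mathbb E\big[Ne^{-hN}(1-e^{-hN'});\,N\le N'\big]\ge\tfrac1{200}\,M\,\partial_hM.$$
The case $N'=\infty$ is immediate, and the last step uses that $x/(e^{hx}-1)$ is decreasing.

The level curve $M=\theta$ therefore has slope $dh/ds$ between $-\theta$ and $-\theta/200$. Following it back from $(s_c+\delta,h)$, with $\theta=M(s_c+\delta,h)$, gives
$$M(s_c,h+\delta\theta/200)\le\theta\le M(s_c,h+\delta\theta).$$
By (6.3), the first inequality implies $\theta\gtrsim\delta|\log\delta|^{3/8}$ for small $\delta$, uniformly in $h$. As $h\downarrow0$, $\theta$ converges to $\mathbb P(N_{s_c+\delta}=\infty)$. In this limit, the second inequality gives
$$\theta\lesssim\delta|\log(\delta\theta)|^{3/8}\lesssim\delta|\log\delta|^{3/8}.$$
This proves (1.7) and completes the proof of Theorem 1.2. ∎

## Appendix A. Verification of the examples

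For random neighbours, (1.3) gives $\beta\le K/((2L+1)^4-1)$. Condition (1.2) is the usual Dirichlet kernel estimate for the uniform distribution on a cube.

For fixed neighbours, take $\kappa\le\frac12$. As $L\to\infty$, the law $\mu_0$ rescaled by $L$ converges to the uniform law on $\{1-\kappa\le|x|\le1\}\subset\mathbb R^4$. This is a mixture of uniform laws on spheres with radii in $[\frac12,1]$. Its Fourier transform $\psi$ therefore satisfies
$$|\psi(k)|\le C(1+|k|)^{-3/2},\qquad1-\psi(k)\ge c\,(1\wedge|k|^2),$$
uniformly in $\kappa$.

Since $|\psi|^3$ is integrable, the threefold convolution has a density bounded uniformly in $\kappa$. We have $\beta\le(K+1)\|\mu_0^{*3}\|_\infty$, so approximation by Riemann sums gives $\limsup_{L\to\infty}\beta\le C\kappa$.

It remains to check (1.2). For small $L|k|$, it follows from Taylor's theorem. Summation by parts gives $|\hat\mu_0(k)|\le C/(\kappa L|k|)$, which covers $L|k|\ge2C/\kappa$. In the remaining range, $\hat\mu_0(k)-\psi(Lk)\to0$ uniformly. Hence (1.2) holds with an absolute constant $\eta$ for $L\ge L_0(\kappa)$.
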